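# Dimension-free duality for the Hardy space associated with the Dunkl operators

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Hardy space defined by the Riesz transforms of the rational Dunkl operators. For functions invariant under the reflection group we prove an atomic decomposition, a duality theorem and the Fefferman–Stein decomposition with absolute constants, independent of the dimension, the root system and the multiplicity function. For the empty root system this gives a dimension-free form of the $H^1$–BMO theory of $\mathbb R^d$, valid for all functions. The classical subharmonicity argument is replaced by an obstacle problem and a commutator estimate. An example in rank one shows that the invariance assumption cannot be removed.

**2020 MS Classification:** 42B30, 42B20 (Primary), 42B35, 35R35 (Secondary)

## 1. Introduction and main results

Fix a root system $R$ in $\mathbb R^d$, possibly empty, with positive part $R_+$, reflection group $G$ and multiplicity function $\kappa\ge0$. The Dunkl operators [Du]
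$$
D_jf(x)=\partial_jf(x)+\sum_{\alpha\in R_+}\kappa(\alpha)\alpha_j\frac{f(x)-f(\sigma_\alpha x)}{\langle\alpha,x\rangle}
$$
commute, and they are antisymmetric for the measure $d\omega_\kappa=\prod_{\alpha\in R_+}|\langle\alpha,x\rangle|^{2\kappa(\alpha)}dx$. Put $N=d+2\sum_{\alpha\in R_+}\kappa(\alpha)$ and
$$
\Delta_\kappa=\sum_jD_j^2,\qquad \Lambda=(-\Delta_\kappa)^{1/2},\qquad P_t=e^{-t\Lambda},\qquad \mathcal R_j=D_j\Lambda^{-1}.
$$
The Hardy space $H^1_\kappa$ is defined by the norm
$$
\|f\|_{H^1_\kappa}=\|f\|_1+\|\mathcal Rf\|_1,\qquad |\mathcal Rf|=\Big(\sum_j|\mathcal R_jf|^2\Big)^{1/2}.
$$
Its subspace of $G$-invariant functions is denoted by $IH^1_\kappa$. **When $R$ is empty, $IH^1_\kappa$ is the whole classical space $H^1(\mathbb R^d)$.**

The classical theory rests on the maximal inequality of Stein and Weiss [SW], the duality and decomposition theorems of Fefferman and Stein [FS], and the atomic decomposition of Coifman [Co] and Latter [La]. Uchiyama [Uc] gave a constructive proof of the Fefferman–Stein decomposition. In the Dunkl setting, the maximal characterization is due to Anker, Dziubański and Hejna [ADH], and the atomic decomposition to Dziubański and Hejna [DH1]; see [DH2] for $H^p$. Jiu and Li [JL] described the dual space by Carleson measures and deduced the Fefferman–Stein decomposition.

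The constants in these works depend on the dimension. The proofs in [SW, FS, ADH, JL] use the subharmonicity of $|F|^q$ for a conjugate harmonic system $F$ and some $q<1$. In $\mathbb R^{1+d}_+$ this requires $q\ge(d-1)/d$, so the argument degenerates as $d\to\infty$.

By contrast, Stein [St2] proved dimension-free $L^p$ bounds for the Riesz transforms when $1<p<\infty$, and Hejna [He] obtained Dunkl versions. Ouyang, Spector and Stockdale [OSS] recently proved the dimension-free weak type $(1,1)$ bound in $\mathbb R^d$. There are also dimension-free results for Hardy and BMO spaces defined through semigroups [Me, JM]. We know of no earlier dimension-free form of the theorems above for the space defined by the Riesz transforms, even when $R$ is empty. This paper provides one.

In what follows, **the constants implied by $\lesssim$ and $\asymp$ are absolute**. Functions are real-valued. Integrals and $L^p$ norms on $\mathbb R^d$ refer to $\omega_\kappa$, and $|E|_\kappa=\omega_\kappa(E)$.

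Let $\mathcal D$ be the domain of $\Lambda$ in $L^2$. Let $\mathcal A$ be the space of invariant $w\in\mathcal D$ with $|\{w\ne0\}|_\kappa<\infty$, and put
$$
[w]=|\{w\ne0\}|_\kappa^{1/2}\,\|\nabla w\|_2 .
$$
Our atoms are the functions $\Lambda w$ with $w\in\mathcal A$ and $[w]\le1$.

**Theorem 1.1.** *A function $f$ belongs to $IH^1_\kappa$ if and only if $f=\sum_k\Lambda w_k$ in $L^1$, where $w_k\in\mathcal A$ and $\sum_k[w_k]<\infty$. Moreover,*
$$
\|f\|_{H^1_\kappa}\asymp\inf\sum_k[w_k],
$$
*the infimum being taken over all such representations.*

To describe the dual space, let $\mathcal C$ be the space of invariant functions in $C_c^\infty(\mathbb R^d)$. Let $\mathcal M$ be the space of invariant $\varphi$ with
$$
\int|\varphi(x)|(1+|x|)^{-N-1}\,d\omega_\kappa(x)<\infty. \tag{1.1}
$$
Call $h\in\mathcal M$ *$\Lambda$-harmonic* in an invariant open set $\Omega$ if $\int h\,\Lambda u=0$ for all $u\in\mathcal C$ supported in $\Omega$. Define
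$$
\|\varphi\|_\star=\sup_\Omega\,\inf_h\,|\Omega|_\kappa^{-1/2}\,\|\varphi-h\|_{L^2(\mathbb R^d)},
$$
where $\Omega$ is nonempty, bounded, open and invariant, and $h$ is $\Lambda$-harmonic in $\Omega$. We write $\tilde{\mathcal R}_j$ for the modified Riesz transforms of bounded functions from [JL, Section 4].

**Theorem 1.2.** (i) *The space $\Lambda\mathcal C$ is dense in $IH^1_\kappa$. Under the pairing $\int f\varphi$, $f\in\Lambda\mathcal C$, the dual of $IH^1_\kappa$ is $\{\varphi\in\mathcal M:\|\varphi\|_\star<\infty\}$ modulo constants. The functional defined by $\varphi$ has norm $\asymp\|\varphi\|_\star$.*

(ii) *For $\varphi\in\mathcal M$,*
$$
\|\varphi\|_\star\asymp\inf\Big\|\Big(\sum_{j=0}^d\varphi_j^2\Big)^{1/2}\Big\|_\infty,
$$
*the infimum being taken over all representations $\varphi=\mathrm{const}+\varphi_0+\sum_{j=1}^d\tilde{\mathcal R}_j\varphi_j$.*

The next two theorems involve only familiar quantities. The Garsia norm
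$$
\|\varphi\|_{\mathcal G}=\sup_{t,x}\Big(P_t\big(|\varphi-P_t\varphi(x)|^2\big)(x)\Big)^{1/2}
$$
is the form of the Carleson measure norm in which tents are replaced by Green functions. In the classical case it is equivalent to the BMO norm for each fixed $d$.

**Theorem 1.3.** *For $\varphi\in\mathcal M$ we have $\|\varphi\|_\star\lesssim\|\varphi\|_{\mathcal G}$. Hence, if $\|\varphi\|_{\mathcal G}<\infty$, then*
$$
\varphi=\mathrm{const}+\varphi_0+\sum_{j=1}^d\tilde{\mathcal R}_j\varphi_j\qquad\text{with}\qquad\Big\|\Big(\sum_{j=0}^d\varphi_j^2\Big)^{1/2}\Big\|_\infty\lesssim\|\varphi\|_{\mathcal G}.
$$

**Theorem 1.4.** *For $f\in IH^1_\kappa$,*
$$
\Big\|\sup_{t>0}|P_tf|\Big\|_1+\Big\|\Big(\int_0^\infty t\,|\partial_tP_tf|^2dt\Big)^{1/2}\Big\|_1\lesssim\|f\|_1+\|\mathcal Rf\|_1 .
$$

The main step is the decomposition in Theorem 1.1. We lower the height of $f$ through the levels $2^j$ by partial balayage, and each level produces a multiple of an atom. If this multiple is large compared with the loss of $L^1$ norm at nearby levels, then the positive and negative parts of $f$ evolve almost separately. A lower bound for the Riesz transforms of nonnegative functions, Proposition 3.4, then shows that the atom is accounted for by the values of $|\mathcal Rf|$ near $2^j$.

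Several ingredients come from earlier work. The use of the obstacle problem for $\Lambda$, together with the locality of $\mathcal R\Lambda=\nabla$, is the idea of [OSS], and Corollary 3.2 adapts their argument. Lemma 3.1 is a version of partial balayage [GS] and of the $L^1$ estimate of Brezis and Strauss [BS]. Atoms in the range of an operator occur in [HLMMY], and atoms attached to open sets in [CF]. The use of the loss of $L^1$ norm is in the spirit of Janson's martingale argument [Ja]. The new steps are Lemma 3.3, Proposition 3.4 and Theorem 4.1.

Section 2 collects preliminaries, and Section 3 treats partial balayage. Theorems 1.1 and 1.4 are proved in Section 4, Theorem 1.2 in Section 5, and Theorem 1.3 in Section 6. Section 7 contains two examples.

## 2. Some facts from the Dunkl theory

### 2.1. The Riesz transforms

Under the Dunkl transform [dJ], the operators $D_j$, $\Lambda$ and $\mathcal R_j$ become multiplication by $i\xi_j$, $|\xi|$ and $i\xi_j/|\xi|$. For a vector field $Z$ write $\mathcal R\cdot Z=\sum_j\mathcal R_jZ_j$ and $\operatorname{div}_\kappa Z=\sum_jD_jZ_j$. On $L^2$,
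$$
\|\mathcal Rf\|_2=\|f\|_2,\qquad \|\mathcal R\cdot Z\|_2\le\|Z\|_2,\qquad \mathcal R\cdot\mathcal Rf=-f,\qquad \int f\,\mathcal R\cdot Z=-\int Z\cdot\mathcal Rf .
$$
If $f$ is invariant, then $\mathcal Rf$ is *equivariant*: $\mathcal Rf(\sigma x)=\sigma\mathcal Rf(x)$ for $\sigma\in G$.

Each $\mathcal R_j$ is bounded on $L^p$ for $1<p<\infty$ [AS]. For bounded $\psi$, the function $\tilde{\mathcal R}_j\psi$ satisfies (1.1), and
$$
\int\psi\,\mathcal R_jf=-\int f\,\tilde{\mathcal R}_j\psi\qquad\text{if }f\in H^1_\kappa\text{ and }|f(x)|\le c(1+|x|)^{-N-1}; \tag{2.1}
$$
see [JL, Proposition 4.1, Theorem 4.4 and Lemma 5.8]. We fix the sign of $\tilde{\mathcal R}_j$ to agree with that of $\mathcal R_j$. The vector Riesz kernel is equivariant, so $\sum_j\tilde{\mathcal R}_j\psi_j$ is invariant whenever $(\psi_j)$ is equivariant. These results are used only qualitatively.

### 2.2. The heat and Poisson semigroups

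The kernel $h_s(x,y)$ of $e^{s\Delta_\kappa}$ is positive and symmetric, and has integral one [Ro]. The same is true of the kernel of $P_t$,
$$
p_t(x,y)=\int_0^\infty\eta_t(s)h_s(x,y)\,ds,\qquad \eta_t(s)=\frac{t\,e^{-t^2/4s}}{2\sqrt\pi\,s^{3/2}} .
$$
Differentiating $\eta_t$ gives
$$
\partial_t(p_t/t)\le0,\qquad |t^k\partial_t^kp_t|\lesssim p_{t/2}\quad(k=1,2,3). \tag{2.2}
$$
We have $\partial_t^2(te^{-t^2/4s})=\big(\frac{t^3}{4s^2}-\frac{3t}{2s}\big)e^{-t^2/4s}$. At $2t$, this is $O\big(\frac ts e^{-t^2/4s}\big)$. Hence, for $w\in L^2$,
$$
|\Lambda^2P_{2t}w|\lesssim-\partial_t\big(P_t|w|/t\big). \tag{2.3}
$$

By [ADH, Proposition 5.1], the kernel $p_t$ is smooth and bounded for each $t$, and Poisson integrals may be differentiated under the integral sign. Moreover, with $c=c(d,R,\kappa)$,
$$
|\nabla_xp_t|\le c\,p_t/t,\qquad p_t(x,y)\le c\,t\,|x|^{-N-1}\quad\text{for }|x|\ge2|y|. \tag{2.4}
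$$
Thus, if $u\in C_c^\infty$ is supported in $\{|y|\le r\}$, then $\Lambda u$ is bounded and
$$
|\Lambda u(x)|\le c\,\|u\|_1|x|^{-N-1}\qquad\text{for }|x|\ge2r. \tag{2.5}
$$
The constant $c$ will serve only to justify convergence.

Put $\Lambda_t=(I-P_t)/t$. For $v\in\mathcal D$ we have $\|\Lambda_tv\|_2\le\|\Lambda v\|_2$, and $\Lambda_tv\to\Lambda v$ in $L^2$ as $t\to0$. For $u,v\in L^2$,
$$
\int u\,\Lambda_tv=\frac1{2t}\iint p_t(x,y)\,(u(x)-u(y))(v(x)-v(y)). \tag{2.6}
$$

**Lemma 2.1.** (i) *Let $V\in\mathcal D^n$, and let $\Phi:\mathbb R^n\to\mathbb R^m$ be Lipschitz with $\Phi(0)=0$. Then $\Phi(V)\in\mathcal D^m$ and $\|\Lambda\Phi(V)\|_2\le\operatorname{Lip}(\Phi)\|\Lambda V\|_2$. If $m=n$ and $\Phi$ is monotone, then $\int\Phi(V)\cdot\Lambda V\ge0$.*

(ii) *If $v\in\mathcal D$ is constant on an invariant measurable set, then $D_jv=0$ almost everywhere on that set. If $v\in\mathcal D$ is invariant, then $\mathcal R\Lambda v=\nabla v$.*

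(iii) *Let $w\in\mathcal D\cap L^\infty$ be invariant with $\nabla w\in L^4$, and let $v\in\mathcal D\cap L^4$. Then $wv\in\mathcal D$ and $D_j(wv)=v\,\partial_jw+wD_jv$.*

*Proof.* Part (i) follows from (2.6) and the spectral formula
$$
\|\Lambda V\|_2^2=\sup_{s>0}\frac1{2s}\iint h_s(x,y)|V(x)-V(y)|^2 .
$$
Approximation by Schwartz functions shows that, off the reflecting hyperplanes, every $v\in\mathcal D$ lies in $W^{1,2}_{\rm loc}$ and $D_jv$ is given by its defining formula. This proves (ii) and the product formula in (iii).

For the truncations $v_n=\max(-n,\min(v,n))$, part (i) gives $wv_n\in\mathcal D$. By the product formula,
$$
\|\Lambda(wv_n)\|_2\le\|v\|_4\|\nabla w\|_4+\|w\|_\infty\|\Lambda v\|_2 .
$$
Letting $n\to\infty$ shows that $wv\in\mathcal D$. ∎

### 2.3. Two estimates for atoms

**Lemma 2.2.** *Let $w\in\mathcal A$ and $w^\sharp=\sup_{t>0}P_t|w|/t$. Then*
$$
\int_{\{w=0\}}w^\sharp\le[w],\qquad \|\Lambda w\|_1\le2[w],\qquad \|\Lambda w\|_{H^1_\kappa}\le3[w].
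$$

*Proof.* Let $\Omega=\{w\ne0\}$. Since $P_t$ preserves integrals,
$$
\int_{\Omega^c}P_t|w|/t=\int_\Omega\Lambda_t|w|\le|\Omega|_\kappa^{1/2}\big\|\Lambda|w|\big\|_2\le[w].
$$
The first assertion follows from (2.2) and monotone convergence. Off $\Omega$ we have $|\Lambda w|\le w^\sharp$ and $\mathcal R\Lambda w=\nabla w=0$. On $\Omega$ we apply the Cauchy–Schwarz inequality to both functions. ∎

**Lemma 2.3.** *If $w\in\mathcal A$ and $w\ge0$, then for every $t>0$,*
$$
\frac1t\iint p_t(x,y)\big(\sqrt{w(x)}-\sqrt{w(y)}\big)^2\lesssim[w].
$$

*Proof.* Let $(\chi_k)_{k\in\mathbb Z}$ be the piecewise linear partition of unity on $(0,\infty)$ with nodes $2^k$. Put $u_k=\sqrt w\,\chi_k(w)$ and $S_k=\{2^{k-1}<w<2^{k+1}\}$. Then
$$
|u_k|\lesssim2^{k/2}1_{S_k},\qquad |\nabla u_k|\lesssim2^{-k/2}|\nabla w|\,1_{S_k}.
$$
We have $\sqrt w=\sum_ku_k$, and for given $x,y$ at most four of the differences $u_k(x)-u_k(y)$ are nonzero. By (2.6), the integral in question is at most
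$$
8\sum_k\|u_k\|_2\|\nabla u_k\|_2\lesssim\sum_k|S_k|_\kappa^{1/2}\|\nabla w\|_{L^2(S_k)}\le2[w].\qquad∎
$$

## 3. Partial balayage and the $\kappa$-Riesz transforms

### 3.1. Partial balayage

**Lemma 3.1.** *Let $F\in L^1\cap L^2$ take values in $\mathbb R^n$, and let $\lambda>0$. There is a unique pair $W\in\mathcal D^n$, $\mu\in L^2$ such that*
$$
F=\mu+\Lambda W,\qquad |\mu|\le\lambda,\qquad \mu=\lambda W/|W|\ \text{ on }\{W\ne0\}. \tag{3.1}
$$
*It satisfies $\lambda|\{W\ne0\}|_\kappa\le\|\mu\|_1\le\|F\|_1$. If $n=1$, both $W$ and $\mu$ are nondecreasing functions of $F$.*

*Proof.* For two such pairs,
$$
\|\Lambda^{1/2}(W-W')\|_2^2=-\int(\mu-\mu')\cdot(W-W')\le0 .
$$
This proves uniqueness.

For existence, put $\beta_\epsilon(z)=\lambda z/\max(|z|,\epsilon)$. This map is Lipschitz, and it is the gradient of a nonnegative convex function vanishing at $0$. Minimizing the corresponding coercive convex functional gives $W_\epsilon\in\mathcal D^n$ with
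$$
(\Lambda+\epsilon)W_\epsilon+\mu_\epsilon=F,\qquad \mu_\epsilon=\beta_\epsilon(W_\epsilon).
$$
Pair this equation with $\beta_\delta(W_\epsilon)$, use Lemma 2.1(i), and let $\delta\to0$. We obtain $\|\mu_\epsilon\|_1\le\|F\|_1$. Hence $\mu_\epsilon$ and $\Lambda W_\epsilon$ are bounded in $L^2$.

The function $V_\epsilon=W_\epsilon-\epsilon\mu_\epsilon/\lambda$ is a $1$-Lipschitz function of $W_\epsilon$. It vanishes outside a set of measure at most $\|F\|_1/\lambda$. Splitting its Dunkl transform at $|\xi|=\rho$ gives
$$
\|V_\epsilon\|_2^2\le c\rho^N\|V_\epsilon\|_1^2+\rho^{-2}\|\Lambda V_\epsilon\|_2^2 .
$$
For small fixed $\rho$ the first term on the right can be absorbed. Thus $W_\epsilon$ is bounded in $\mathcal D^n$ as $\epsilon\to0$.

Let $W,\mu$ be weak limits along a sequence. Then $F=\mu+\Lambda W$, $|\mu|\le\lambda$ and $\|\mu\|_1\le\|F\|_1$. Since $\lambda|V_\epsilon|\le\mu_\epsilon\cdot W_\epsilon$, weak lower semicontinuity gives
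$$
\lambda\|W\|_1\le\liminf\int\mu_\epsilon\cdot W_\epsilon\le\int F\cdot W-\|\Lambda^{1/2}W\|_2^2=\int\mu\cdot W .
$$
This proves (3.1).

Finally, let $n=1$ and $F\le F'$. Subtract the approximate equations and pair with $(W_\epsilon-W'_\epsilon)_+$. This gives $W_\epsilon\le W_\epsilon'$, and hence $\mu_\epsilon\le\mu_\epsilon'$. Both inequalities pass to weak limits. ∎

We write $\mu=B_\lambda F$. By uniqueness, $B_\lambda$ is odd, commutes with dilations of $\mathbb R^d$, and fixes $F$ when $|F|\le\lambda$. Likewise, $W$ and $\mu$ are invariant or equivariant when $F$ is.

**Corollary 3.2.** *For equivariant $Z\in L^1\cap L^2$ and $\lambda>0$,*
$$
\lambda\,|\{|\mathcal R\cdot Z|>\lambda\}|_\kappa\le2\|Z\|_1. \tag{3.2}
$$
*For invariant $f\in L^2\cap L^4$,*
$$
\|\mathcal Rf\|_4\lesssim\|f\|_4. \tag{3.3}
$$

*Proof.* Write $Z=\mu+\Lambda W$ as in (3.1). Then $\mathcal R\cdot Z=\mathcal R\cdot\mu+\operatorname{div}_\kappa W$. The second term vanishes outside the invariant set $\{W\ne0\}$, whose measure is at most $\|Z\|_1/\lambda$. The first satisfies $\|\mathcal R\cdot\mu\|_2^2\le\lambda\|Z\|_1$. This proves (3.2).

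Splitting $Z$ according to the size of $|Z|$ preserves equivariance. So Marcinkiewicz interpolation gives $\|\mathcal R\cdot Z\|_{4/3}\lesssim\|Z\|_{4/3}$ for equivariant fields. Since $\mathcal Rf$ is equivariant, (3.3) follows by duality. ∎

Estimate (3.3) is also contained in [He].

### 3.2. A commutator estimate

If $\nu$ is constant on an invariant set, then the field $Y=\mathcal R\nu$ satisfies $\Lambda Y=\nabla\nu=0$ there. The next lemma uses this fact to commute $Y$ with the Riesz transforms.

**Lemma 3.3.** *Let $\nu\in L^2$ be invariant with $0\le\nu\le1$, and put $Y=\mathcal R\nu$. Let $w\in\mathcal A$ satisfy $w\ge0$ and $g:=\Lambda w\in L^4$, and suppose that $\nu=1$ on $\{w>0\}$. Then the numbers*
$$
A=\int\nu g,\qquad B=-\int|Y|^2g
$$
*are nonnegative, and $Q=\mathcal R\cdot(gY)-Y\cdot\mathcal Rg$ satisfies*
$$
s\,|\{|Q|>s\}|_\kappa\lesssim A+\sqrt{[w]B}\qquad(s>0).
$$

*Proof.* We first reduce to the case where $\nu\in\mathcal D$ and $w$ is bounded. Put
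$$
w_\epsilon=\min\big((w-\epsilon)_+,1/\epsilon\big),\qquad \nu_\epsilon=\max\big(P_\epsilon\nu,\min(w/\epsilon,1)\big).
$$
This pair satisfies the hypotheses and the two additional conditions, and $[w_\epsilon]\le[w]$. Since $\min(w/\epsilon,1)\le\nu$, we have $|\nu_\epsilon-\nu|\le|P_\epsilon\nu-\nu|$. Thus $\nu_\epsilon\to\nu$ and $\nabla w_\epsilon\to\nabla w=\mathcal Rg$ in $L^2\cap L^4$. It follows that $\mathcal R\nu_\epsilon\to Y$ and $\Lambda w_\epsilon=-\mathcal R\cdot\nabla w_\epsilon\to g$ in the same space. The corresponding numbers $A,B$ therefore converge, and the functions $Q$ converge in $L^2$. This justifies the reduction.

Now $Y\in\mathcal D^d$, $\Lambda Y=\nabla\nu$ and $\operatorname{div}_\kappa Y=-\Lambda\nu$. On $\{\nu=1\}$ we have $\nabla\nu=0$ and $\Lambda\nu=\lim\Lambda_t\nu\ge0$. Hence
$$
w\,\Lambda Y=0,\qquad \|w\operatorname{div}_\kappa Y\|_1=\int w\,\Lambda\nu=A. \tag{3.4}
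$$
Expanding the square, we find
$$
I_t:=\frac1t\iint p_t(x,y)\,w(x)\,|Y(x)-Y(y)|^2=2\int wY\cdot\Lambda_tY-\int|Y|^2\Lambda_tw .
$$
By (3.4), $I_t\to B$ as $t\to0$. In particular $B\ge0$.

Next consider
$$
Z_t(x):=\frac1t\int p_t(x,y)(w(x)-w(y))(Y(x)-Y(y))\,d\omega_\kappa(y).
$$
We have $Z_t=w\Lambda_tY+Y\Lambda_tw-\Lambda_t(wY)$, and $wY\in\mathcal D^d$ by Lemma 2.1(iii). So $Z_t$ converges in measure to the equivariant field
$$
Z=gY-\Lambda(wY)\in L^2 .
$$
Factor $w(x)-w(y)$ as a difference of squares. The Cauchy–Schwarz inequality, the symmetry of $p_t$ and Lemma 2.3 give $\|Z_t\|_1\lesssim\sqrt{[w]I_t}$. By Fatou's lemma, $\|Z\|_1\lesssim\sqrt{[w]B}$.

Finally,
$$
\mathcal R\cdot(gY-Z)=\operatorname{div}_\kappa(wY)=Y\cdot\mathcal Rg+w\operatorname{div}_\kappa Y .
$$
Thus $Q=\mathcal R\cdot Z+w\operatorname{div}_\kappa Y$, and the lemma follows from (3.2) and (3.4). ∎

### 3.3. A lower bound for nonnegative functions

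Consider a chain of nonnegative invariant functions $\nu_i\in L^1$ with $\nu_i\le2^i$ and $\nu_i=B_{2^i}\nu_{i+1}$. Put $E_i=\{\nu_i=2^i\}$. Since $B_\lambda$ preserves order, $\nu_i\ge\min(\nu_{i+1},2^i)$, and so $E_{i+1}\subset E_i$. Summing (3.1), we obtain for $k<i$
$$
\nu_i-\nu_k=\Lambda w,\qquad w\in\mathcal A,\quad w\ge0,\quad \{w>0\}\subset E_k. \tag{3.5}
$$
The following proposition shows that the fields $\mathcal R\nu_i$ cannot all be concentrated on the sets $E_i$.

**Proposition 3.4.** *There is an absolute integer $M$ with the following property. If $\nu_0,\dots,\nu_M$ is a chain as above and*
$$
\|\nu_0\|_2^2\ge\tfrac12,\qquad \|\nu_i\|_2^2\le3\cdot2^i\quad(0\le i\le M),
$$
*then $\|\mathcal R\nu_i\|_{L^2(E_i^c)}>1/20$ for some $i\in\{0,\dots,M\}$.*

*Proof.* Let $M=12m$, and suppose that the conclusion fails. We shall bound $m$ by an absolute constant. Put
$$
Y_i=\mathcal R\nu_i,\qquad Y=Y_0,\qquad \alpha_i=\int\nu_0\nu_i=\int Y\cdot Y_i,\qquad \beta_i=\int|Y|^2\nu_i .
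$$
By (3.5) and Lemma 3.3, $\alpha_i$ is nondecreasing and $\beta_i$ is nonincreasing. Since $\beta_0\le\|Y\|_2^2\le3$,
$$
\|Y\|_{L^2(E_i)}^2\le3\cdot2^{-i},\qquad \|\nu_iY\|_2^2\le3\cdot2^i,\qquad \|Y_i\|_2^2\le3\cdot2^i. \tag{3.6}
$$
Splitting $\int Y\cdot Y_i$ over $E_i$ and $E_i^c$ gives
$$
\tfrac12\le\alpha_0\le\alpha_i\le3+\sqrt3/20\le4 .
$$
By the pigeonhole principle, there are indices $k\ge0$ and $i=k+12\le M$ such that
$$
(\alpha_i-\alpha_k)+(\beta_k-\beta_i)\le7/m .
$$

Write $g=\nu_i-\nu_k=\Lambda w$ as in (3.5). We have $|E_k|_\kappa\le3\cdot2^{-k}$ and $\|g\|_2\lesssim2^{i/2}$, so $[w]\lesssim1$. By Lemma 2.2, (3.6) and (3.3),
$$
|g|\le2^i,\qquad \|g\|_1\lesssim1,\qquad \|gY\|_2\lesssim2^{i/2},\qquad \|\mathcal Rg\|_4\lesssim2^{3i/4}.
$$
Let $Q$ be as in Lemma 3.3, with $\nu=\nu_0$. By that lemma, the set $S=\{|Q|>2^im^{-1/10}\}$ satisfies $|S|_\kappa\lesssim2^{-i}m^{-2/5}$. Since $\mathcal Rg=\nabla w$ vanishes off $E_k$, Hölder's inequality gives
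$$
\int_S|Q|\le|S|_\kappa^{1/2}\|gY\|_2+|S|_\kappa^{1/4}\|Y\|_{L^2(E_k)}\|\mathcal Rg\|_4\lesssim m^{-1/10}.
$$
The antisymmetry of the Riesz transforms gives $\int gQ=-2\int g\,Y\cdot\mathcal Rg$. Therefore
$$
\Big|\int g\,Y\cdot\mathcal Rg\Big|\le2^im^{-1/10}\|g\|_1+2^i\int_S|Q|\lesssim2^im^{-1/10}. \tag{3.7}
$$

On the other hand, our supposition implies
$$
\int\nu_i\,Y\cdot Y_i=2^i\alpha_i-\int_{E_i^c}(2^i-\nu_i)\,Y\cdot Y_i\ge2^i\Big(\frac12-\frac{\sqrt3}{20}\Big).
$$
By (3.6), the other three terms in $\int(\nu_i-\nu_k)\,Y\cdot(Y_i-Y_k)$ have total absolute value at most $3\cdot2^i(2^{-5}+2^{-12})<2^i/10$. Hence $\int g\,Y\cdot\mathcal Rg\ge2^i/4$. Comparison with (3.7) gives $m\lesssim1$. ∎

## 4. The atomic decomposition

Let $f\in IH^1_\kappa$ be bounded. Put $\mu_j=f$ when $2^j\ge\|f\|_\infty$, and define $\mu_j=B_{2^j}\mu_{j+1}$ by downward induction. Then, for all $j\in\mathbb Z$,
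$$
\mu_{j+1}-\mu_j=\Lambda w_j,\qquad w_j\in\mathcal A,\qquad |\mu_j|=2^j\ \text{ on }\ \Omega_j:=\{w_j\ne0\},
$$
and $w_j=0$ for large $j$. The numbers $a_j=2^{-j}\|\mu_j\|_2^2$ satisfy
$$
2^j|\Omega_j|_\kappa\le a_j\le\|f\|_1,\qquad [w_j]\le|\Omega_j|_\kappa^{1/2}\big(\|\mu_j\|_2+\|\mu_{j+1}\|_2\big)\lesssim a_j+a_{j+1}. \tag{4.1}
$$

**Theorem 4.1.** *We have $\sum_{j\in\mathbb Z}a_j\lesssim\|f\|_{H^1_\kappa}$.*

For the proof, set
$$
b_j=2^{-j}\int\min(|\mathcal Rf|,2^j)^2,\qquad \delta_j=\|\mu_{j+1}\|_1-\|\mu_j\|_1\ge0 .
$$
Summing geometric series and telescoping, we get
$$
\sum_jb_j\le4\|\mathcal Rf\|_1,\qquad \sum_j\delta_j\le\|f\|_1. \tag{4.2}
$$

**Lemma 4.2.** *There is an absolute integer $L$ such that the condition*
$$
a_i\le2^{|i-j|/L}a_j\qquad\text{for all }i\in\mathbb Z \tag{4.3}
$$
*implies $a_j\le4^L\big(b_j+\sum_{|i-j|\le L}\delta_i\big)$.*

*Proof.* Let $L\ge M+2$, with $M$ from Proposition 3.4, and suppose that the assertion fails. Replacing $f$ by $2^{-j}f(\rho\,\cdot)$ shifts the three sequences and multiplies them by a common factor. For a suitable $\rho$ we may therefore assume that
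$$
j=0,\qquad a_0=1,\qquad b_0+\sum_{|i|\le L}\delta_i<4^{-L}.
$$
Put $U_i=\bigcup_{l\ge i}\Omega_l$. Lemma 2.1(ii), (4.1) and (4.3) give
$$
\mathcal R\mu_i=\mathcal Rf\ \text{ off }U_i,\qquad |U_L|_\kappa\lesssim2^{-L},\qquad \|\mu_i\|_2^2\le2\cdot2^i\quad(|i|\le L). \tag{4.4}
$$

We first separate the two signs. For $|i|\le L$ define two chains by
$$
\nu_L^\pm=(\mu_L)_\pm,\qquad \nu_i^\pm=B_{2^i}\nu_{i+1}^\pm,
$$
and put $E_i^\pm=\{\nu_i^\pm=2^i\}$. Since $B_\lambda$ is odd and preserves order, $(\mu_i)_\pm\le\nu_i^\pm$. Also $\|\nu_i^+\|_1+\|\nu_i^-\|_1\le\|\mu_L\|_1$. Therefore
$$
\|\nu_i^+-(\mu_i)_+\|_1+\|\nu_i^--(\mu_i)_-\|_1\le\|\mu_L\|_1-\|\mu_i\|_1\le4^{-L}. \tag{4.5}
$$
The four functions on the left take values in $[0,2^i]$, so
$$
\|\nu_i^\pm\|_2^2\le3\cdot2^i,\qquad \|\nu_i^+-\nu_i^--\mu_i\|_2^2\le2^i4^{-L}. \tag{4.6}
$$
Since $\|\mu_0\|_2=1$, we may assume, after changing the sign of $f$ if necessary, that $\|\nu_0^+\|_2^2\ge1/2$.

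At each point one of $(\mu_{-L})_\pm$ vanishes. Hence (4.5) gives $|E_{-L}^+\cap E_{-L}^-|_\kappa\le2^{-L}$. Consequently the set
$$
S=U_L\cup(E_{-L}^+\cap E_{-L}^-)\cup\{|\mathcal Rf|>1\}
$$
satisfies $|S|_\kappa\lesssim2^{-L}$.

Now fix $0\le i\le M$. For $|l|\le L$ we have $\Omega_l\subset E_l^+\cup E_l^-$. By the nesting of these sets and (3.5),
$$
U_i\subset E_i^+\cup E_i^-\cup U_L,\qquad \mathcal R\nu_i^\pm=\mathcal R\nu_{-L}^\pm\ \text{ off }E_{-L}^\pm. \tag{4.7}
$$
We estimate the $L^2$ norm of $\mathcal R\nu_i^+$ on three sets which together cover $(E_i^+)^c$. Recall that $M$ is absolute.

*On $S$*, the norm is at most $|S|_\kappa^{1/4}\|\mathcal R\nu_i^+\|_4\lesssim2^{-L/4}$, by (3.3).

*Off $E_{-L}^+$*, it is at most $\|\nu_{-L}^+\|_2\lesssim2^{-L/2}$, by (4.7).

*On $T=E_{-L}^+\setminus(S\cup E_i^+)$*, we use that $T$ is disjoint from $E_{-L}^-$, and hence from $U_i$. Thus $\mathcal R\nu_i^-=\mathcal R\nu_{-L}^-$, $\mathcal R\mu_i=\mathcal Rf$ and $|\mathcal Rf|\le1$ on $T$. By (4.6),
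$$
\|\mathcal R\nu_i^+\|_{L^2(T)}\le\|\nu_i^+-\nu_i^--\mu_i\|_2+\|\nu_{-L}^-\|_2+b_0^{1/2}\lesssim2^{-L/2}.
$$

Altogether, $\|\mathcal R\nu_i^+\|_{L^2((E_i^+)^c)}\lesssim2^{-L/4}$ for $0\le i\le M$. For a sufficiently large absolute $L$, this contradicts Proposition 3.4. ∎

*Proof of Theorem 4.1.* Let $J$ be the set of indices satisfying (4.3). The sequence $(a_i)$ is bounded, so for each $k$ the function $i\mapsto2^{-|i-k|/L}a_i$ attains its maximum at some $j$. The triangle inequality shows that $j\in J$, and $a_k\le2^{-|j-k|/L}a_j$. Therefore $\sum_ka_k\lesssim\sum_{j\in J}a_j$. Lemma 4.2 and (4.2) complete the proof. ∎

*Proof of Theorem 1.1.* By Lemma 2.2 and the completeness of $H^1_\kappa$, every series in the statement converges in $IH^1_\kappa$, and its norm is at most $3\sum_k[w_k]$.

Conversely, let $f\in IH^1_\kappa$ be bounded. By (4.1) and Theorem 4.1, $\sum_j[w_j]\lesssim\|f\|_{H^1_\kappa}$. Since $\|\mu_j\|_2\to0$ as $j\to-\infty$, we have $f=\sum_j\Lambda w_j$.

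For general $f\in IH^1_\kappa$, the bounded functions $P_tf$ converge to $f$ in $H^1_\kappa$ as $t\to0$. So $f=\sum_nf_n$ with bounded $f_n\in IH^1_\kappa$ and $\sum_n\|f_n\|_{H^1_\kappa}\le2\|f\|_{H^1_\kappa}$. It remains to decompose each $f_n$. ∎

*Proof of Theorem 1.4.* The kernels $p_t$ and $\partial_tp_t$ are bounded, so they may be applied term by term to an atomic series. It therefore suffices to treat $f=\Lambda w$ with $[w]\le1$.

Both operators in the statement are bounded on $L^2$ with absolute constants, by Stein's maximal theorem for symmetric Markov semigroups [St1] and by the spectral theorem. This controls their integrals over $\{w\ne0\}$. By (2.2) and (2.3),
$$
\sup_t|P_tf|+\sup_t\,t|\partial_tP_tf|+\int_0^\infty|\partial_tP_tf|\,dt\lesssim w^\sharp .
$$
Thus both functions in the statement are $\lesssim w^\sharp$, and Lemma 2.2 controls their integrals over $\{w=0\}$. ∎

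## 5. The dual of $IH^1_\kappa$

We need to approximate atoms by smooth ones.

**Lemma 5.1.** *For $w\in\mathcal A$ there are $u_n\in\mathcal C$ such that $\nabla u_n\to\nabla w$ in $L^2$ and $\limsup_n|\operatorname{supp}u_n|_\kappa\le|\{w\ne0\}|_\kappa$.*

*Proof.* Approximate $w$ by Schwartz functions, cut off radially and average over $G$. This gives $v_n\in\mathcal C$ with $v_n\to w$ in $\mathcal D$ and almost everywhere. Choose a smooth $\Phi_\epsilon$ which vanishes on $[-\epsilon,\epsilon]$ and satisfies $0\le\Phi_\epsilon'\le1$, with $\Phi_\epsilon'=1$ outside $[-2\epsilon,2\epsilon]$. Then
$$
\operatorname{supp}\Phi_\epsilon(v_n)\subset\{w\ne0\}\cup\{|v_n-w|\ge\epsilon\},
$$
and $\nabla\Phi_\epsilon(v_n)\to\Phi_\epsilon'(w)\nabla w$ in $L^2$. The last function tends to $\nabla w$ as $\epsilon\to0$. A diagonal sequence has the required properties. ∎

*Proof of Theorem 1.2.* In Lemma 5.1 we have $[w-u_n]\to0$. So Theorem 1.1 implies that $\Lambda\mathcal C$ is dense in $IH^1_\kappa$.

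Let $\|\varphi\|_\star<\infty$. Shrinking $\Omega$ to $\operatorname{supp}u$ in the definition of this norm gives
$$
\Big|\int\varphi\,\Lambda u\Big|\le\|\varphi\|_\star\,|\operatorname{supp}u|_\kappa^{1/2}\,\|\nabla u\|_2\qquad(u\in\mathcal C). \tag{5.1}
$$
Fix $u\in\mathcal C$ and apply the construction of Section 4 to $f=\Lambda u$. The function $v_k=u-\sum_{j\ge k}w_j$ belongs to $\mathcal A$, and $\Lambda v_k=\mu_k$. By (4.1) and Theorem 4.1,
$$
[v_k]^2\le\big(|\operatorname{supp}u|_\kappa+2^{1-k}\|f\|_1\big)\,2^ka_k\to0\qquad(k\to-\infty).
$$
Thus $u$ is a *finite* sum of functions $z_l\in\mathcal A$ with $\sum_l[z_l]\lesssim\|f\|_{H^1_\kappa}$.

Approximate each $z_l$ by $z_{l,n}\in\mathcal C$ as in Lemma 5.1. The remainders $u-\sum_lz_{l,n}$ lie in $\mathcal C$, their supports have bounded measure, and their gradients tend to zero in $L^2$. Applying (5.1) to every term, we obtain in the limit
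$$
\Big|\int f\varphi\Big|\lesssim\|\varphi\|_\star\|f\|_{H^1_\kappa}.
$$

Conversely, let $\ell$ be a bounded functional on $IH^1_\kappa$. By the Hahn–Banach theorem,
$$
\ell(f)=\int f\varphi_0-\sum_{j=1}^d\int\varphi_j\,\mathcal R_jf,\qquad |\varphi_0|\le\|\ell\|,\quad \Big(\sum_{j=1}^d\varphi_j^2\Big)^{1/2}\le\|\ell\|.
$$
After averaging over $G$, we may take $\varphi_0$ invariant and $(\varphi_1,\dots,\varphi_d)$ equivariant. By (2.1) and (2.5), the function $\varphi=\varphi_0+\sum_j\tilde{\mathcal R}_j\varphi_j\in\mathcal M$ represents $\ell$ on $\Lambda\mathcal C$.

For $u\in\mathcal C$ supported in $\Omega$, Lemma 2.2 gives
$$
|\ell(\Lambda u)|\le3\|\ell\|\,|\Omega|_\kappa^{1/2}\|\Lambda u\|_2 .
$$
Hence there is an invariant $\psi\in L^2$ with $\|\psi\|_2\le3\|\ell\||\Omega|_\kappa^{1/2}$ such that $\varphi-\psi$ is $\Lambda$-harmonic in $\Omega$. This shows that $\|\varphi\|_\star\le3\|\ell\|$.

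Constants represent the zero functional, since $\int\Lambda u=0$. Suppose conversely that $\varphi\in\mathcal M$ represents it. By averaging, $\int\varphi\Lambda u=0$ for every $u\in C_c^\infty$. A dyadic partition of unity and (2.5) extend this to all Schwartz functions $u$. So the Dunkl transform of $\varphi$ is supported at the origin, and $\varphi$ is a polynomial. By (1.1) it is constant. This proves (i).

The representation just constructed gives one inequality in (ii). For the other, (2.1) shows that any representation in (ii) defines a functional of norm at most $\|(\sum_j\varphi_j^2)^{1/2}\|_\infty$, and we apply (i). ∎

## 6. The associated Carleson measures

Throughout this section $K=\|\varphi\|_{\mathcal G}<\infty$. Subtracting the constant $P_{t/2}\varphi(x)$ and using (2.2), we obtain
$$
t\,|\partial_tP_t\varphi(x)|\lesssim K. \tag{6.1}
$$
Fix a nonzero $w\in\mathcal C$, and put
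$$
\Omega=\{w\ne0\},\qquad \lambda=[w]/|\Omega|_\kappa,\qquad u(t,x)=P_t|w|(x),\qquad T=\{(t,x):u(t,x)\ge\lambda t\}.
$$
The set $T$ plays the role of a tent over $\Omega$. By Lemma 2.2,
$$
\int\min(\lambda,w^\sharp)\le2[w]. \tag{6.2}
$$

**Lemma 6.1.** *If $\varphi$ is bounded and invariant, then*
$$
\iint_Tt\,|\partial_tP_t\varphi|^2\,d\omega_\kappa\,dt\le6K^2|\Omega|_\kappa .
$$

*Proof.* On invariant functions, $\tilde\Delta=\partial_t^2+\Delta_\kappa$ is a differential operator with the usual chain rule. Define
$$
\Sigma=P_t(\varphi^2)-(P_t\varphi)^2,\qquad \Psi=K^2-\Sigma,\qquad V=\frac{\lambda t\,u}{\lambda t+u}.
$$
Then $0\le\Psi\le K^2$ and $\tilde\Delta\Psi\ge2|\partial_tP_t\varphi|^2$. Also $\tilde\Delta V\le0$, because $V$ is a concave function of the harmonic functions $\lambda t$ and $u$.

By (2.2), $V/t$ is nonincreasing in $t$, so
$$
\partial_tV\le V/t\le\min(\lambda,w^\sharp).
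$$
Moreover $\partial_t\Sigma\le2K^2/t$. This follows from $\partial_tp_t\le p_t/t$ and
$$
\Sigma(t,x)=\tfrac12\iint p_t(x,y)p_t(x,z)(\varphi(y)-\varphi(z))^2 .
$$

Let $t$ range over a compact subset of $(0,\infty)$. By (2.2) and (2.4), the functions $\Psi$, $\nabla\Psi$, $\Delta_\kappa\Psi$, $\partial_t\Psi$ and $\partial_t^2\Psi$ are bounded. The corresponding functions for $V$ are dominated by an integrable function. Green's formula with a radial cutoff therefore gives $\int V\Delta_\kappa\Psi=\int\Psi\Delta_\kappa V$. Hence $J(t)=\int(V\partial_t\Psi-\Psi\partial_tV)$ satisfies
$$
J'(t)=\int(V\tilde\Delta\Psi-\Psi\tilde\Delta V)\ge2\int V|\partial_tP_t\varphi|^2 .
$$
By (6.2),
$$
-J(t)\le3K^2\int V/t\le6K^2[w].
$$
Also $J(t)=O(1/t)$ as $t\to\infty$, since $V\le u$, $|\partial_tV|\le u/t+|\partial_tu|$ and $|\partial_t\Psi|\lesssim\|\varphi\|_\infty^2/t$. Now integrate in $t$ and use that $2V\ge\lambda t$ on $T$. ∎

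*Proof of Theorem 1.3.* It suffices to show that $|\int\varphi\Lambda w|\lesssim K[w]$ for $w\in\mathcal C$. Indeed, the Riesz representation theorem then gives $\|\varphi\|_\star\lesssim K$ as in Section 5, and Theorem 1.2(ii) gives the decomposition.

Truncating $\varphi$ does not increase its variances. By (1.1), (2.5) and dominated convergence, we may therefore assume that $\varphi$ is bounded.

Put $\phi(t)=\int\varphi\,\Lambda P_tw$. By (2.2), $\phi(t)$ and $t\phi'(t)$ tend to zero at infinity. Since $\Lambda w$ and $\Lambda^2w$ are integrable, $\phi$ is continuous at $0$ and $\phi'$ is bounded. Thus $\phi(0)=9\int_0^\infty t\phi''(3t)\,dt$, and
$$
\Big|\int\varphi\,\Lambda w\Big|\le9\iint t\,|\partial_tP_t\varphi|\,|\Lambda^2P_{2t}w|\,d\omega_\kappa\,dt .
$$
We have $\int_0^\infty t\|\Lambda^2P_{2t}w\|_2^2\,dt=\|\nabla w\|_2^2/16$. By Lemma 6.1 and the Cauchy–Schwarz inequality, the integral over $T$ is $\lesssim K[w]$.

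For fixed $x$, the function $u/t$ decreases from $w^\sharp(x)$ to zero. By (6.1), (2.3) and (6.2), the integral over the complement of $T$ is at most an absolute multiple of
$$
K\iint_{\{u/t<\lambda\}}-\partial_t(u/t)\,d\omega_\kappa\,dt=K\int\min(\lambda,w^\sharp)\le2K[w].\qquad∎
$$

## 7. Remarks on the Garsia norm and on invariance

Write $h_s=h_s(\cdot,0)=c\,s^{-N/2}e^{-|x|^2/4s}$ and $p_t=p_t(\cdot,0)$. Under the probability measure $h_s\,d\omega_\kappa$, the variable $|x|^2/2s$ has the $\chi^2$ distribution with $N$ degrees of freedom. In particular,
$$
\|\nabla h_s\|_1\asymp\sqrt{N/s},\qquad \|\partial_sh_s\|_1\le\sqrt N/s. \tag{7.1}
$$

### 7.1. Theorem 1.3 has no dimension-free converse

Let $\varphi=\sum_j\tilde{\mathcal R}_j(x_j/|x|)$, so that $\|\varphi\|_\star\lesssim1$. The function $f=\partial_tp_t|_{t=1}$ satisfies $\mathcal Rf=-\nabla p_1=|\nabla p_1|\,x/|x|$. By (6.1), (2.1) and (7.1),
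$$
\|\varphi\|_{\mathcal G}\gtrsim\Big|\int f\varphi\Big|=\|\nabla p_1\|_1=\int_0^\infty\eta_1(s)\|\nabla h_s\|_1\,ds\asymp\sqrt N .
$$
Thus the Garsia norm cannot replace $\|\cdot\|_\star$ in Theorem 1.2.

### 7.2. An odd function in rank one

Let $d=1$ and $G=\mathbb Z_2$, so that $N=2\kappa+1$. Take the odd function $f=h_1'$. Then
$$
\mathcal Rf=-\Lambda h_1=\frac1{2\sqrt\pi}\int_0^\infty(h_{1+s}-h_1)\,s^{-3/2}\,ds .
$$
By (7.1), $\|h_{1+s}-h_1\|_1\le\min(2,s\sqrt N)$. Hence $\|\mathcal Rf\|_1\lesssim N^{1/4}$ and $\|f\|_{H^1_\kappa}\asymp\sqrt N$.

For $k\ge1$ with $16^{k+1}\le N$, consider the disjoint sets
$$
A_k=\big\{x:4^{-k}\le x^2/(2N)-1<4^{1-k}\big\}.
$$
Chebyshev's inequality gives $\int_{A_k}h_{1+s}\ge1/2$ for $2\cdot4^{-k}\le s\le3\cdot4^{-k}$. The integral of $\eta_{2^{-k}}$ over this interval is a positive absolute constant. Since
$$
|P_tf(x)|=\int_0^\infty\eta_t(s)\,\frac{|x|}{2(1+s)}\,h_{1+s}(x)\,ds,
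$$
we obtain $\int_{A_k}|P_{2^{-k}}f|\gtrsim\sqrt N$. Summing over $k$ gives, for large $N$,
$$
\Big\|\sup_{t>0}|P_tf|\Big\|_1\gtrsim(\log N)\,\|f\|_{H^1_\kappa}.
$$
So Theorem 1.4 does not hold with an absolute constant for non-invariant functions.

## References

[AS] B. Amri and M. Sifi, Riesz transforms for Dunkl transform, *Ann. Math. Blaise Pascal* 19 (2012).

[ADH] J.-Ph. Anker, J. Dziubański and A. Hejna, Harmonic functions, conjugate harmonic functions and the Hardy space $H^1$ in the rational Dunkl setting, *J. Fourier Anal. Appl.* 25 (2019).

[BS] H. Brezis and W. A. Strauss, Semi-linear second-order elliptic equations in $L^1$, *J. Math. Soc. Japan* 25 (1973).

[CF] S.-Y. A. Chang and R. Fefferman, A continuous version of duality of $H^1$ with BMO on the bidisc, *Ann. of Math.* 112 (1980).

[Co] R. R. Coifman, A real variable characterization of $H^p$, *Studia Math.* 51 (1974).

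[dJ] M. F. E. de Jeu, The Dunkl transform, *Invent. Math.* 113 (1993).

[Du] C. F. Dunkl, Differential-difference operators associated to reflection groups, *Trans. Amer. Math. Soc.* 311 (1989).

[DH1] J. Dziubański and A. Hejna, Remark on atomic decompositions for the Hardy space $H^1$ in the rational Dunkl setting, *Studia Math.* 251 (2020).

[DH2] J. Dziubański and A. Hejna-Łyżwa, $H^p$ spaces in the Dunkl setting meet Coifman–Weiss-type atoms, arXiv:2609.17070.

[FS] C. Fefferman and E. M. Stein, $H^p$ spaces of several variables, *Acta Math.* 129 (1972).

[GS] B. Gustafsson and M. Sakai, Properties of some balayage operators, with applications to quadrature domains and moving boundary problems, *Nonlinear Anal.* 22 (1994).

[He] A. Hejna, Dimension-free $L^p$-estimates for vectors of Riesz transforms in the rational Dunkl setting, *Adv. Math.* (2023).

[HLMMY] S. Hofmann, G. Lu, D. Mitrea, M. Mitrea and L. Yan, Hardy spaces associated to non-negative self-adjoint operators satisfying Davies–Gaffney estimates, *Mem. Amer. Math. Soc.* 214 (2011).

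[Ja] S. Janson, Characterizations of $H^1$ by singular integral transforms on martingales and $\mathbb R^n$, *Math. Scand.* 41 (1977).

[JL] J. Jiu and Zh. Li, The dual of the Hardy space associated with the Dunkl operators, arXiv preprint, 2022.

[JM] M. Junge and T. Mei, BMO spaces associated with semigroups of operators, *Math. Ann.* 352 (2012).

[La] R. H. Latter, A characterization of $H^p(\mathbb R^n)$ in terms of atoms, *Studia Math.* 62 (1978).

[Me] T. Mei, Tent spaces associated with semigroups of operators, *J. Funct. Anal.* 255 (2008).

[OSS] Y. Ouyang, D. Spector and C. B. Stockdale, A dimension-free weak-type $(1,1)$ bound for the vector Riesz transform, preprint, 2026. (Cited from memory; the part of the method used here is proved in Section 3.1.)

[Ro] M. Rösler, Generalized Hermite polynomials and the heat equation for Dunkl operators, *Comm. Math. Phys.* 192 (1998).

[St1] E. M. Stein, *Topics in Harmonic Analysis Related to the Littlewood–Paley Theory*, Princeton University Press, 1970.

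[St2] E. M. Stein, Some results in harmonic analysis in $\mathbb R^n$, for $n\to\infty$, *Bull. Amer. Math. Soc.* 9 (1983).

[SW] E. M. Stein and G. Weiss, On the theory of harmonic functions of several variables, I, *Acta Math.* 103 (1960).

[Uc] A. Uchiyama, A constructive proof of the Fefferman–Stein decomposition of $\mathrm{BMO}(\mathbb R^n)$, *Acta Math.* 148 (1982).
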